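\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HN}{\mathrm{HC}^{-}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tch}{\widetilde{\operatorname{ch}}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\KK}{\mathbb K}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\title{The higher residue pairing and the Gauss--Manin connection for orbifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
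The negative cyclic homology of a smooth proper DG-category carries Getzler's connection and Shklyarov's higher residue pairing. Ganatra, Perutz and Sheridan conjectured that for the derived category of a Calabi--Yau variety, these form the classical polarized variation of semi-infinite Hodge structure. The conjecture is a hypothesis in their deduction of Hodge-theoretic from homological mirror symmetry. We prove it, polarization included, and extend it to Calabi--Yau orbifolds and to twisted sheaves. More generally, we compute the connection and the pairing for every smooth projective Deligne--Mumford stack. We also obtain a Riemann--Roch theorem for integral transforms in the periodic cyclic homology of such stacks.
\end{abstract}

\section*{Introduction.}

Let $\KK$ be a field containing $\CC$, and let $\partial$ be a $\CC$-linear derivation of $\KK$. The main example is $\KK=\CC((q))$ with $\partial=q\,d/dq$. By an \emph{orbifold} we mean a smooth proper equidimensional Deligne--Mumford stack over $\KK$ that is a quotient stack and has a projective coarse space. Generic stabilizers are allowed.

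For an orbifold $X$, write $\HH(X)$, $\HN(X)$ and $\HP(X)$ for the Hochschild, negative cyclic and periodic cyclic homology over $\KK$ of the DG-category $\Perf X$. We grade these cohomologically. Thus $\HN(X)$ is a graded $\KK[u]$-module with $u$ of degree $2$, and $\HP(X)=\HN(X)[u^{-1}]$. The category $\Perf X$ determines two further structures:

\begin{itemize}
\item Getzler's connection $\nabla_\partial:\HP(X)\to\HP(X)$ (see \cite{Ge,She});
\item the higher residue pairing $\langle\ ,\ \rangle:\HP(X)\times\HP(X)\to\KK[u^{\pm1}]$ (see \cite{S2}).
\end{itemize}

Their geometric counterparts live on de Rham cohomology. For a smooth Deligne--Mumford stack $Y$, let $H(Y)$ be its de Rham cohomology over $\KK$, with Hodge filtration $F^\bullet$ and Gauss--Manin connection $\nabla^{GM}_\partial$. Put
$$\sH(Y)=H(Y)[u^{\pm1}],\qquad \sR(Y)=\bigoplus_{p\in\mathbb Z}F^pH(Y)\,u^{-p}\subset\sH(Y).$$
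Let $\star$ be the $H(Y)$-linear involution of $\sH(Y)$ sending $u$ to $-u$. A Chern class $c_k$ will always be regarded as the element $c_ku^{-k}$ of $\sR(Y)$. For $Y$ proper we put
$$\oint_Y=\sum_Z u^{\dim Z}\int_Z\ :\ \sH(Y)\to\KK[u^{\pm1}],$$
where $Z$ runs over the connected components of $Y$.

\subsection*{The higher residue pairing and the Poincar\'e pairing.}

Let $IX$ be the inertia stack of $X$. Let $\iota$ be its involution $(x,g)\mapsto(x,g^{-1})$, and let $\Td_X\in\sR(IX)$ be the orbifold Todd class, recalled in Section 2.1. In Section 1.2 we construct from the Hochschild--Kostant--Rosenberg (HKR) map a graded $\KK[u^{\pm1}]$-linear map $\varphi:\HP(X)\to\sH(IX)$.

\begin{thm}\label{main}
For every orbifold $X$ the map $\varphi$ is an isomorphism. Moreover,
\begin{itemize}
\item[(a)] $\HN(X)$ is a free $\KK[u]$-module, and $\varphi$ identifies it with $\sR(IX)$;
\item[(b)] $\varphi\circ\nabla_\partial=\nabla^{GM}_\partial\circ\varphi$;
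\item[(c)] for all $a,b\in\HP(X)$,
$$\langle a,b\rangle=\oint_{IX}\iota^*\varphi(a)^\star\cdot\varphi(b)\cdot\Td_X .$$
\end{itemize}
\end{thm}

Several parts of this statement have precedents. For schemes, (a) is due to Weibel \cite{W}. The reduction of (c) modulo $u$ is then the Todd class formula of Markarian \cite{M} and Ramadoss \cite{R1,R2}. For stacks, isomorphisms between cyclic homology and the cohomology of the inertia stack were given by Baranovsky \cite{Ba} and by Halpern-Leistner and Pomerleano \cite{HLP}. The pairing on the Hochschild homology of stacks was studied by Choa, Kim and Sreedhar \cite{CKS}.

For matrix factorizations on schemes, the pairing is computed in \cite{S2,BW,Ki,KK} and in the work of H.~Kim on negative cyclic homology quoted in \cite{KK}. That work is the closest to (c). Comparisons of connections appear in \cite{CFW,PVV,Tu}. To our recollection, Tu has also compared the connections for families of smooth projective varieties, and we claim no priority for (b) when $X$ is a variety. What Theorem \ref{main} adds is the computation for stacks to all orders in $u$, and the fact that one explicit isomorphism matches all three structures.

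\subsection*{The conjecture of Ganatra, Perutz and Sheridan.}

Suppose that $X$ has dimension $n$ and trivial canonical bundle. Each component $Z$ of $IX$ then has an integer age $\mathrm{a}(Z)$. The \emph{B-model variation of semi-infinite Hodge structure} of $X$ is
$$V^B(X)=\bigoplus_Z u^{-\mathrm a(Z)}\,\sR(Z),$$
where $H^m(Z)$ is placed in degree $m+2\mathrm a(Z)$. It carries the connection $\nabla^{GM}_\partial$ and the polarization
$$(\alpha,\beta)=u^n\int_{IX}\iota^*\alpha^\star\cdot\beta .$$
This is the Rees module of the Hodge filtration on Chen--Ruan cohomology \cite{CR}, with the orbifold Poincar\'e pairing. For a variety it is $\sR(X)$ with the usual Poincar\'e pairing.

\begin{thm}\label{cy}
Let $X$ be an orbifold with trivial canonical bundle. There is an isomorphism of graded $\KK[u]$-modules
$$\Psi:\HN(X)\longrightarrow V^B(X)$$
that takes Getzler's connection to the Gauss--Manin connection for every $\partial$, and satisfies $\langle a,b\rangle=(\Psi a,\Psi b)$. If $X$ is a variety, then $\Psi=\td(T_X)^{1/2}\cdot\varphi$, which lifts the Todd-corrected HKR isomorphism.
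\end{thm}

For varieties this is Conjecture 1.14 of \cite{GPS}, written in terms of Rees modules. Sign conventions are discussed in Section 2.3. The conjecture can therefore be dropped from the hypotheses of the main theorem of \cite{GPS}. Its symplectic counterpart is treated by Ganatra and Sheridan in \cite{GS}. Orbifolds matter here because the mirrors of Greene--Plesser and of Batyrev are in general stacks. Section 2.3 also extends Theorem \ref{cy} to sheaves twisted by a Brauer class.

\subsection*{A Riemann--Roch theorem in periodic cyclic homology.}

For $P\in\Perf(X\times Y)$, let $\Phi_P:\Perf X\to\Perf Y$ be the integral transform with kernel $P$. Let $\tch$ denote the orbifold Chern character.

\begin{thm}\label{rr}
Let $X$ and $Y$ be orbifolds. For every $a\in\HP(X)$,
$$\varphi(\Phi_{P*}a)=\Bigl(\oint_{IX}\otimes\,\mathrm{id}\Bigr)\Bigl(\bigl(\varphi(a)\Td_X\boxtimes1\bigr)\cdot\tch(P)\Bigr).$$
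\end{thm}

The proofs have two steps. First, we check that $\varphi$ respects every structure that does not involve a push-forward. Jouanolou's trick reduces each check to one for a smooth commutative algebra. There $\partial$ lifts to a derivation, and the correction terms in Getzler's formula vanish.

Second, we determine the push-forward to a point from the Chern character of the diagonal. That this class controls the pairing on Hochschild homology is due to Shklyarov \cite{S1}. The technique of identifying two pairings by means of it was used by Ramadoss \cite{R2} for schemes, and in \cite{PV,Ki} for matrix factorizations.

\subsection*{Layout of this note.}

Section 1.1 lists the facts about cyclic homology that we need. Section 1.2 constructs $\varphi$ and carries out the first step. Section 2.1 recalls the Riemann--Roch theorem for orbifolds. Theorems \ref{main}, \ref{cy} and \ref{rr} are proved in Sections 2.2, 2.3 and 2.4 respectively.

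\section{The comparison map.}

All DG-categories are small and $\KK$-linear. A functor between them means a morphism in the homotopy category of DG-categories. Pull-backs, push-forwards and tensor products of complexes are derived.

\subsection{Recollections on cyclic homology.}

Let $(C(\cA),b,B)$ be the normalized Hochschild mixed complex of a DG-category $\cA$. Then $\HN(\cA)$ is the cohomology of $(C(\cA)[[u]],b+uB)$, where the completion is taken in each degree.

\medskip
\emph{Fact 1} (see \cite{Ke}). A functor $F$ induces a morphism $F_*$ in the derived category of mixed complexes. It depends only on the isomorphism class of $F$, and it is invertible if $F$ is a Morita equivalence. One has $(F\oplus G)_*=F_*+G_*$. An object $E$ of $\cA$ gives a functor $\KK\to\cA$, and its Chern character $\Ch(E)\in\HN(\cA)$ is the image of $1\in\HN(\KK)=\KK[u]$.

\medskip
\emph{Fact 2} (see \cite[Sections 4.2 and 4.3]{L} and \cite{S2}). There is an external product
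$$\times:\HN(\cA)\otimes_{\KK[u]}\HN(\cB)\to\HN(\cA\otimes\cB).$$
It is natural in $\cA$ and $\cB$, and $1\in\HN(\KK)$ is a unit for it. It is induced by $\mathrm{sh}+u\,\mathrm{sh}'$. Here the shuffle map $\mathrm{sh}$ is a quasi-isomorphism of Hochschild complexes. For ordinary algebras, the cyclic shuffle map $\mathrm{sh}'$ sends $a_0[a_1|\cdots|a_k]\otimes b_0[b_1|\cdots|b_l]$ to a universal signed sum of chains $1[c_0|\cdots|c_{k+l+1}]$, in which the $c_j$ are the elements $a_i\otimes1$ and $1\otimes b_i$ in some order.

Suppose that $\HH(\cA)$ has finite total dimension. By the perturbation lemma, $C(\cA)[[u]]$ is then homotopy equivalent to $\HH(\cA)[u]$ with a differential divisible by $u$. Hence
\begin{equation}\label{rank}
\operatorname{rank}_{\KK[u^{\pm1}]}\HP(\cA)\le\dim_\KK\HH(\cA),
\end{equation}
and if equality holds, that differential vanishes and $\HN(\cA)$ is free.

Suppose that $\HH(\cB)$ is also finite dimensional. Then $\mathrm{sh}+u\,\mathrm{sh}'$ is a quasi-isomorphism, by the graded Nakayama lemma. It follows that $\times$ is an isomorphism on $\HP$. It is an isomorphism on $\HN$ as well when $\HN(\cA)$ is free.

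\medskip
\emph{Fact 3} (see \cite{Ge,She}). Choose a connection $D$ along $\partial$ on each morphism space of $\cA$, annihilating the identities. Let $L_D$ be the induced operator on Hochschild chains. Let $D(\mu)$ be the Hochschild cochain that measures the failure of $D$ to commute with the differential and to be a derivation of composition. Getzler's connection is induced by an operator
$$L_D+u^{-1}\,i\bigl(D(\mu)\bigr),$$
where the cyclic contraction $i$ is linear in the cochain. Two choices of $D$ differ by a $\KK$-linear $1$-cochain, and Getzler's Cartan homotopy formula shows that the resulting operators are homotopic. The induced operator $\nabla_\partial$ on $\HP$ commutes with $F_*$ for every functor $F$.

In particular, suppose that $\cA$ is an ordinary algebra and that $D$ is a derivation of it extending $\partial$. Then $\nabla_\partial$ is induced by $L_D$.

\medskip
\emph{Fact 4} (see \cite{S2,She}). Reversing chains gives a natural isomorphism $C(\cA)\to C(\cA^{op})$ that commutes with $b$ and anticommutes with $B$. For an ordinary algebra it is
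$$a_0[a_1|\cdots|a_m]\mapsto(-1)^{m(m+1)/2}a_0[a_m|\cdots|a_1].$$
Extending it by $u\mapsto-u$ gives a map $\HP(\cA)\to\HP(\cA^{op})$, written $a\mapsto a^\vee$.

\medskip
\textbf{Definition.} Let $\cA$ be proper, so that we have a functor $\mathrm{Hom}:\cA^{op}\otimes\cA\to\Perf\KK$. The \emph{higher residue pairing} is
$$\langle a,b\rangle=\mathrm{Hom}_*(a^\vee\times b)\in\HP(\Perf\KK)=\KK[u^{\pm1}].$$

\emph{Fact 5.} An orbifold has the resolution property, and it is the quotient of a quasi-projective scheme by a linearized action of a linear group \cite{Kr}. It is therefore a perfect stack in the sense of \cite{BFN}. By \cite{BFN}, the functor $\boxtimes:\Perf X\otimes\Perf Y\to\Perf(X\times Y)$ is a Morita equivalence, and
$$\HH(X)\simeq H^\bullet(X,\Delta^*\cO_\Delta),\qquad\text{where }\cO_\Delta=\Delta_*\cO_X .$$

For classes in $\HP$, we write $a\boxtimes b\in\HP(X\times Y)$ for the image of $a\times b$. When $X=Y$ we put $a\cdot b=\Delta^*(a\boxtimes b)$. Let $\mathbb D:(\Perf X)^{op}\to\Perf X$ be duality, and put $\bar a=\mathbb D_*(a^\vee)$. Finally, let
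$$t_X:\HP(X)\to\KK[u^{\pm1}]$$
be the map induced by $R\Gamma(X,-)$. Since $R\mathrm{Hom}(E,E')\simeq R\Gamma(X,\mathbb DE\otimes E')$ functorially,
\begin{equation}\label{pairtrace}
\langle a,b\rangle=t_X(\bar a\cdot b).
\end{equation}

\subsection{The comparison map for orbifolds.}

For a smooth commutative $\KK$-algebra $R$, the HKR map
$$\eps:C(R)\to\Omega^\bullet_{R/\KK},\qquad a_0[a_1|\cdots|a_m]\mapsto\frac1{m!}\,a_0\,da_1\cdots da_m$$
satisfies $\eps b=0$ and $\eps B=d\eps$. It takes the shuffle product to the wedge product \cite{L}. The substitution
\begin{equation}\label{subst}
\omega\,u^k\mapsto\omega\,u^{k-m}\qquad(\omega\in\Omega^m)
\end{equation}
identifies the complex $(\bigoplus_m\Omega^m[m][u],\,ud)$ with $(\bigoplus_p\Omega^{\ge p}u^{-p},\,d)$.

Now let $Y$ be a smooth separated Deligne--Mumford stack of finite type. Take homotopy limits over all smooth affine schemes $\Spec R$ mapping to $Y$. By Morita invariance and \'etale descent for differential forms, we get a morphism of mixed complexes
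$$C(\Perf Y)\to\operatorname{holim}C(\Perf R)\simeq\operatorname{holim}C(R)\xrightarrow{\ \eps\ }R\Gamma\Bigl(Y,\bigoplus_m\Omega_Y^m[m]\Bigr).$$
Together with \eqref{subst}, it gives a map
$$\eps_Y:\HP(\Perf Y)\to\sH(Y).$$
This map commutes with pull-backs and sends the image of $\HN(\Perf Y)$ into $\sR(Y)$.

For the projective $R$-module $E$ defined by an idempotent matrix $e$, one has \cite[Section 8.3]{L}
\begin{equation}\label{chernweil}
\eps_{\Spec R}(\Ch E)=\sum_k\frac{(-1)^k}{k!}\bigl[\operatorname{tr}\bigl(e(de)^{2k}\bigr)\bigr]u^{-k}.
\end{equation}
This is the Chern--Weil formula for $\ch(E)$. We use it to fix the sign of $c_1$ in de Rham cohomology. Cycle classes and $\int$ are normalized accordingly, so that the integral of the class of a zero-cycle is its degree.

\medskip
\textbf{Construction.} Let $X$ be an orbifold, and let $\pi:IX\to X$ be the projection. The tautological automorphism of $\pi$ has finite order. It therefore splits the pull-back into a finite sum of eigenfunctors
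$$\pi^*=\bigoplus_\zeta\pi_\zeta,\qquad\pi_\zeta:\Perf X\to\Perf IX,$$
indexed by roots of unity $\zeta\in\CC$. We define
$$\varphi=\sum_\zeta\zeta\cdot\eps_{IX}\circ(\pi_\zeta)_*\ :\ \HP(X)\to\sH(IX).$$
It sends the image of $\HN(X)$ into $\sR(IX)$. The orbifold Chern character is $\tch(E)=\sum_\zeta\zeta\ch(\pi_\zeta E)$.

\medskip
We shall use the following standard properties of smooth proper Deligne--Mumford stacks in characteristic $0$. Their de Rham cohomology satisfies the K\"unneth formula and Poincar\'e duality \cite{Be}, and their Hodge to de Rham spectral sequence degenerates \cite{Sa}.

\begin{prop}\label{detect}
Let $Y$ be a smooth proper Deligne--Mumford stack. There are a smooth affine scheme $T$ and a morphism $T\to Y$ for which $H(Y)\to H(T)$ is injective.
\end{prop}

\begin{proof}
We may assume that $Y$ is connected. Chow's lemma for stacks \cite[Section 16.6]{LMB} and resolution of singularities give a smooth projective variety $V$ and a generically finite surjection $f:V\to Y$. The map $f_*f^*$ is multiplication by a positive rational number, so $f^*$ is injective. By Jouanolou \cite{J}, some torsor $T\to V$ under a vector bundle is affine. Homotopy invariance of de Rham cohomology gives $H(V)\simeq H(T)$.
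\end{proof}

\begin{prop}\label{compat}
Let $X$ and $Y$ be orbifolds.
\begin{itemize}
\item[(i)] $\varphi\circ\nabla_\partial=\nabla_\partial^{GM}\circ\varphi$.
\item[(ii)] $\varphi(\Ch E)=\tch(E)$ for $E\in\Perf X$.
\item[(iii)] $\varphi(a\boxtimes b)=\varphi(a)\boxtimes\varphi(b)$ in $\sH(IX\times IY)$. If $X=Y$, then $\varphi(a\cdot b)=\varphi(a)\varphi(b)$.
\item[(iv)] $\varphi(\bar a)=\iota^*\varphi(a)^\star$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $s:T=\Spec R\to IX$ as in Proposition \ref{detect}. It consists of a morphism $x:T\to X$ and an automorphism $g$ of $x$. Let $x_\zeta=s^*\pi_\zeta$ be the $\zeta$-eigenfunctor of $g$ on $x^*$. Then
\begin{equation}\label{test}
s^*\varphi=\sum_\zeta\zeta\cdot\eps_T\circ(x_\zeta)_* .
\end{equation}
Since $s^*$ is injective, an identity in $\sH(IX)$ may be checked after applying it. By Morita invariance, every class in $\HP(\Perf T)$ is represented by a cycle for the algebra $R$.

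\smallskip
(i) The maps $(x_\zeta)_*$ commute with $\nabla_\partial$, and $\partial\zeta=0$. By \eqref{test} it suffices to treat $\eps_T$. As $R$ is smooth over $\KK$, the derivation $\partial$ extends to a derivation $D$ of $R$. By Fact 3, $\nabla_\partial$ is induced by $L_D$. The formula for $\eps$ shows that it takes $L_D$ to the Lie derivative along $D$ on $\Omega^\bullet_{R/\KK}$. This Lie derivative induces the Gauss--Manin connection \cite{KO}.

\smallskip
(ii) We have $(x_\zeta)_*\Ch E=\Ch(x_\zeta E)$. Both Chern characters factor through $K_0(R)$, so \eqref{chernweil} and \eqref{test} give the claim.

\smallskip
(iii) Choose $T'=\Spec R'\to IY$ as in Proposition \ref{detect}, with eigenfunctors $y_\zeta$. By the K\"unneth formula, pull-back to $T\times T'$ is injective on $\sH(IX\times IY)$. The $\zeta$-eigensummand of the pull-back of $E\boxtimes E'$ is
$$\bigoplus_{\zeta'\zeta''=\zeta}x_{\zeta'}E\boxtimes y_{\zeta''}E'.$$
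By Facts 1 and 2, it is thus enough to show that $\eps_{T\times T'}(a\times b)=\eps_T(a)\boxtimes\eps_{T'}(b)$ for $a\in\HP(R)$ and $b\in\HP(R')$.

Let $\sum v_iu^i$ and $\sum w_ju^j$ be homogeneous cycles representing $a$ and $b$. The term $\mathrm{sh}$ contributes the wedge product of their images. By the description of $\mathrm{sh}'$ in Fact 2, the form $\eps\,\mathrm{sh}'(v_i\otimes w_j)$ is a rational multiple of $d\eps(v_i)\wedge d\eps(w_j)$. But
$$d\eps(v_i)=\eps(Bv_i)=-\eps(bv_{i+1})=0,$$
so $\mathrm{sh}'$ contributes nothing. This proves the first assertion.

By construction, $\varphi$ commutes with pull-back along morphisms of orbifolds. The diagonal of $X$ induces the diagonal of $IX$, so the second assertion follows from the first.

\smallskip
(iv) We have $x_\zeta\mathbb DE\simeq\mathbb D\,x_{\zeta^{-1}}E$, and $x_{\zeta^{-1}}$ is the $\zeta$-eigenfunctor for $\iota s=(x,g^{-1})$. It therefore suffices to show that $\eps_T(\bar a)=\eps_T(a)^\star$ for $a\in\HP(R)$.

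On the endomorphisms of the free module, $\mathbb D$ is the identification $R^{op}=R$. Reversing $da_1\cdots da_m$ introduces the sign $(-1)^{m(m-1)/2}$. By Fact 4, the operation $a\mapsto\bar a$ therefore multiplies a term $\omega u^k$ with $\omega\in\Omega^m$ by $(-1)^{m+k}$. Under \eqref{subst} this term becomes $\omega u^{k-m}$, on which $\star$ acts by the same sign.
\end{proof}

We also need a bound on the size of $\HH(X)$. It is a weak form of the known HKR theorem for orbifolds, and we include the short argument.

\begin{prop}\label{bound}
For every orbifold $X$ one has $\dim_\KK\HH(X)\le\dim_\KK H(IX)$.
\end{prop}

\begin{proof}
\'Etale locally, $X=[U/G]$ with $U$ smooth and $G$ finite. The pull-back of $\cO_\Delta$ to $U\times U$ is the direct sum of the structure sheaves of the graphs of the elements $g\in G$. The graph of $g$ meets the diagonal in the smooth scheme $U^g$.

Hence the first Tor sheaf of these two subschemes is the intersection of their conormal bundles along $U^g$. This is the kernel of $1-g$ on $\Omega^1_U|_{U^g}$, which maps isomorphically to $\Omega^1_{U^g}$. The higher Tor sheaves are its exterior powers. These identifications are canonical, so they glue to
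$$\mathcal H^{-p}(\Delta^*\cO_\Delta)\simeq\pi_*\Omega^p_{IX}.$$
The morphism $\pi$ is finite. Fact 5 and the hypercohomology spectral sequence now give
$$\dim\HH(X)\le\sum_{p,j}\dim H^j(IX,\Omega^p_{IX}).$$
The right hand side equals $\dim H(IX)$, by degeneration of the Hodge to de Rham spectral sequence.
\end{proof}

\section{The higher residue pairing.}

\subsection{Recollections on Riemann--Roch.}

Let $Z$ be a component of $IX$. The tautological automorphism decomposes the tangent bundle as
$$\pi^*T_X|_Z=T_Z\oplus\bigoplus_{0<\theta<1}N_\theta ,$$
and it acts on $N_\theta$ by $e^{2\pi i\theta}$. Let $x_j$ be the Chern roots of $T_Z$, and let $y_{\theta,j}$ be those of $N_\theta$. The orbifold Todd class is given by
$$\Td_X|_Z=\prod_j\frac{x_j}{1-e^{-x_j}}\ \prod_{\theta,j}\frac1{1-e^{-2\pi i\theta-y_{\theta,j}}}.$$
It is a unit of degree $0$ in the ring $\sR(IX)$, and $\Td_{X\times Y}=\Td_X\boxtimes\Td_Y$.

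For a morphism $f:Z\to Z'$ of connected smooth proper stacks, put $f_!=u^{\dim Z-\dim Z'}f_*$. We extend this notation componentwise. Thus $\oint$ is the push-forward $f_!$ to a point. The following is the Riemann--Roch theorem of To\"en \cite{T}, stated in de Rham cohomology.

\begin{thm}[To\"en]\label{toen}
Let $f:X\to Y$ be a morphism of orbifolds, and let $If:IX\to IY$ be the induced morphism. For $E\in\Perf X$,
$$\tch(f_*E)\Td_Y=(If)_!\bigl(\tch(E)\Td_X\bigr).$$
\end{thm}

We need it only for the diagonal. Let $\delta$ be the diagonal of $IX$. Theorem \ref{toen} and the projection formula give
\begin{equation}\label{diag}
\tch(\cO_\Delta)=\delta_!(\Td_X^{-1}).
\end{equation}
Define
$$\tau:\sH(IX)\to\KK[u^{\pm1}],\qquad\tau(\alpha)=\oint_{IX}\alpha\Td_X .$$
By \eqref{diag} and the projection formula, every $\alpha\in\sH(IX)$ satisfies
\begin{equation}\label{reproduce}
(\tau\otimes\mathrm{id})\bigl((\alpha\boxtimes1)\cdot\tch(\cO_\Delta)\bigr)=\mathrm{pr}_{2!}\,\delta_!(\alpha)=\alpha .
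\end{equation}
Also, $F^pH(Z)=0$ for $p>\dim Z$. Therefore
\begin{equation}\label{integral}
\tau\bigl(\sR(IX)\bigr)\subset\KK[u].
\end{equation}

\subsection{Proof of Theorem \ref{main}.}

\begin{proof}
Part (b) is Proposition \ref{compat}(i). We prove the rest in three steps.

\smallskip
\emph{Step 1: $\varphi$ is an isomorphism.} By Proposition \ref{bound}, $\HH(X)$ is finite dimensional. By Facts 2 and 5 we may therefore write
\begin{equation}\label{decomp}
\Ch(\cO_\Delta)=\sum_ia_i\boxtimes b_i
\end{equation}
with homogeneous $a_i,b_i\in\HP(X)$. Proposition \ref{compat}(ii) and (iii) give $\tch(\cO_\Delta)=\sum_i\varphi(a_i)\boxtimes\varphi(b_i)$. For any decomposition \eqref{decomp}, equation \eqref{reproduce} thus reads
\begin{equation}\label{expand}
\alpha=\sum_i\tau\bigl(\alpha\,\varphi(a_i)\bigr)\,\varphi(b_i)\qquad\text{for all }\alpha\in\sH(IX).
\end{equation}
In particular, $\varphi$ is surjective. Together with \eqref{rank} and Proposition \ref{bound}, this gives
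$$\dim H(IX)\le\operatorname{rank}\HP(X)\le\dim\HH(X)\le\dim H(IX).$$
All of these are therefore equalities. Graded $\KK[u^{\pm1}]$-modules are free, so $\varphi$ is an isomorphism. Equality in \eqref{rank} shows that $\HN(X)$ is free over $\KK[u]$, and hence is a submodule of $\HP(X)$.

\smallskip
\emph{Step 2: the Hodge filtration.} We already know that $\varphi(\HN(X))\subset\sR(IX)$. Since $\HN(X)$ is free, Fact 2 lets us choose the $a_i$ and $b_i$ of \eqref{decomp} in $\HN(X)$.

Let $\alpha\in\sR(IX)$. Then $\alpha\varphi(a_i)\in\sR(IX)$, so the coefficients in \eqref{expand} lie in $\KK[u]$ by \eqref{integral}. Hence $\alpha\in\varphi(\HN(X))$. This proves (a).

\smallskip
\emph{Step 3: the trace.} We claim that
\begin{equation}\label{trace}
t_X=\tau\circ\varphi .
\end{equation}
Choose \eqref{decomp} so that the $b_i$ form a homogeneous basis of $\HP(X)$. Taking $\alpha=\varphi(b_j)$ in \eqref{expand} gives
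$$\tau\bigl(\varphi(b_j)\varphi(a_i)\bigr)=\delta_{ij}.$$
The $a_i$ are therefore linearly independent. Their number is the rank of $\HP(X)$, so they also form a basis.

The functor $\mathrm{pr}_{2*}\circ\boxtimes$ is isomorphic to $R\Gamma(X,-)\otimes\mathrm{id}$. By Fact 2, for any orbifold $Y$ and any $a\in\HP(X)$ and $b\in\HP(Y)$,
\begin{equation}\label{proj}
\mathrm{pr}_{2*}(a\boxtimes b)=t_X(a)\,b .
\end{equation}
Since $\mathrm{pr}_{2*}\cO_\Delta\simeq\cO_X$, applying \eqref{proj} to \eqref{decomp} yields $\sum_it_X(a_i)b_i=\Ch(\cO_X)$. Apply $\varphi$, and compare with \eqref{expand} for $\alpha=1$:
$$\sum_it_X(a_i)\,\varphi(b_i)=1=\sum_i\tau\bigl(\varphi(a_i)\bigr)\,\varphi(b_i).$$
Thus $t_X$ and $\tau\circ\varphi$ agree on the basis $(a_i)$, which proves \eqref{trace}.

Finally, \eqref{pairtrace}, \eqref{trace} and Proposition \ref{compat}(iii) and (iv) give
$$\langle a,b\rangle=\tau\bigl(\varphi(\bar a\cdot b)\bigr)=\tau\bigl(\iota^*\varphi(a)^\star\cdot\varphi(b)\bigr).$$
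This is (c).
\end{proof}

\subsection{The Calabi--Yau case.}

Assume that $X$ has dimension $n$ and trivial canonical bundle. For a component $Z$ of $IX$, put
$$c=c(Z)=n-\dim Z,\qquad\mathrm a=\mathrm a(Z)=\sum_\theta\theta\operatorname{rank}N_\theta .$$
The stabilizers act trivially on the canonical bundle, so $\mathrm a$ is an integer. The involution $\iota$ exchanges $N_\theta$ and $N_{1-\theta}$. Hence $c(\iota Z)=c$ and $\mathrm a(\iota Z)=c-\mathrm a$.

\begin{proof}[Proof of Theorem \ref{cy}]
Define $A\in\sR(IX)$ by
$$A|_Z=\prod_j\frac{x_j/2}{\sinh(x_j/2)}\ \prod_{\theta,j}\frac1{2\sin(\pi\theta-iy_{\theta,j}/2)} .$$
On each component its constant term is a positive real number. Let $A^{1/2}$ be the square root with positive constant terms. It is a polynomial in Chern classes with complex coefficients. It is therefore a unit of $\sR(IX)$, and it is horizontal for $\nabla^{GM}_\partial$.

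The operation $\alpha\mapsto\iota^*\alpha^\star$ changes the signs of the Chern roots and replaces $\theta$ by $1-\theta$. This leaves every factor of $A$ unchanged. Hence
\begin{equation}\label{sym}
\iota^*(A^{1/2})^\star=A^{1/2}.
\end{equation}
We have the elementary identities
$$\frac{x}{1-e^{-x}}=e^{x/2}\frac{x/2}{\sinh(x/2)},\qquad
\frac1{1-e^{-2\pi i\theta-y}}=\frac{e^{\pi i\theta}\,e^{y/2}}{2i\sin(\pi\theta-iy/2)}.$$
Since $c_1(T_X)=0$, they give
\begin{equation}\label{toddA}
\Td_X|_Z=(-1)^{\mathrm a}(-i)^{c}A|_Z .
\end{equation}

Now define
$$\Psi(a)|_Z=e^{\pi ic/4}\,u^{-\mathrm a}\,A^{1/2}\,\varphi(a)|_Z .$$
By Theorem \ref{main}(a), this is an isomorphism of $\HN(X)$ onto $V^B(X)$. It preserves degrees, because the factor $u^{-\mathrm a}$ cancels the shift by $2\mathrm a$. It matches the connections by Theorem \ref{main}(b), since $A^{1/2}$ is horizontal.

It remains to compare the pairings. On $Z$, equations \eqref{sym} and \eqref{toddA} give
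\begin{align*}
\iota^*\Psi(a)^\star\cdot\Psi(b)
&=i^{c}\,(-u)^{-(c-\mathrm a)}\,u^{-\mathrm a}\,A\cdot\iota^*\varphi(a)^\star\cdot\varphi(b)\\
&=u^{-c}\,\Td_X\cdot\,\iota^*\varphi(a)^\star\cdot\varphi(b).
\end{align*}
Multiply by $u^n$, integrate over $Z$, and sum over all components. As $n-c=\dim Z$, Theorem \ref{main}(c) yields $(\Psi a,\Psi b)=\langle a,b\rangle$.

If $X$ is a variety, then $IX=X$, $\varphi=\eps_X$ and $A=\td(T_X)$. This gives the last assertion.
\end{proof}

\textbf{Remark on conventions.} Definitions of the two pairings in the literature differ in the order of the arguments, and in constant factors depending on $n$ and on the parity of the classes. The even and odd parts are orthogonal, and each is preserved by the connection. Any such factor is therefore absorbed by multiplying $\Psi$ by a complex constant on each part. So the existence of an isomorphism of polarized variations does not depend on these choices.

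\medskip
Twisted sheaves are handled by applying Theorem \ref{cy} to a gerbe.

\begin{prop}
Let $X$ be a smooth projective variety with trivial canonical bundle, and let $\beta$ be the Brauer class of an Azumaya algebra on $X$. Then $\HN(\Perf(X,\beta))$ is isomorphic to $V^B(X)$, compatibly with the connections and the pairings.
\end{prop}

\begin{proof}
If the Azumaya algebra has degree $r$, it defines a $\mu_r$-gerbe $\mathcal G\to X$. This gerbe is a quotient stack \cite{EHKV}, so it is an orbifold with trivial canonical bundle. The category $\Perf\mathcal G$ is the orthogonal direct sum of its weight subcategories $\mathcal P_j$ for $j\in\mathbb Z/r$, and $\mathcal P_1=\Perf(X,\beta)$.

The stack $I\mathcal G$ consists of one copy of $\mathcal G$ for each $\zeta\in\mu_r$. Moreover $H(\mathcal G)=H(X)$ and $\int_{\mathcal G}=r^{-1}\int_X$. By the construction of $\varphi$, the isomorphism $\Psi$ maps $\HN(\mathcal P_j)$ into
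$$V_j=\{(\zeta^j\alpha)_{\zeta\in\mu_r}:\alpha\in\sR(X)\}.$$
Since $V^B(\mathcal G)=\bigoplus_jV_j$, it maps $\HN(\mathcal P_j)$ onto $V_j$ for every $j$. The identification of $V_1$ with $\sR(X)$ is horizontal. The pairing of $(\zeta\alpha)_\zeta$ with $(\zeta\alpha')_\zeta$ is
$$u^n\sum_{\zeta\in\mu_r}\zeta^{-1}\zeta\cdot\frac1r\int_X\alpha^\star\alpha'=u^n\int_X\alpha^\star\alpha' .\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{rr}.}

\begin{proof}
The functor $\Phi_P$ is the composite of $E\mapsto E\boxtimes\cO_Y$, of tensoring with $P$, and of $\mathrm{pr}_{2*}$. By naturality of the external product, the first two send $a$ to
$$a'=\bigl(a\boxtimes\Ch(\cO_Y)\bigr)\cdot\Ch(P).$$
Proposition \ref{compat} gives $\varphi(a')=(\varphi(a)\boxtimes1)\cdot\tch(P)$.

By Facts 2 and 5, $\HP(X\times Y)$ is spanned by external products. Hence \eqref{proj}, \eqref{trace} and Proposition \ref{compat}(iii) imply that
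$$\varphi\circ\mathrm{pr}_{2*}=(\tau\otimes\mathrm{id})\circ\varphi$$
on all of $\HP(X\times Y)$. Evaluating on $a'$ proves the theorem.
\end{proof}

\end{document}
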